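# Nonlinear Gregory–Laflamme instability of black strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schwarzschild black string is nonlinearly unstable as a solution of the Einstein vacuum equations, in every dimension $D\ge5$ and for every circle length above the Gregory–Laflamme threshold. We construct a smooth vacuum spacetime that converges exponentially to the string in the infinite past. Its time slices are arbitrarily small perturbations of the string. In their evolution, a curvature invariant that vanishes on every uniform string reaches a fixed size. We also determine the exact range of unstable wavenumbers for spherically symmetric linear perturbations.

## 1. Introduction

### 1.1 The problem and previous results

Fix $n\ge2$ and $L>0$, and let $\gamma$ be the round metric on $S^n$. The black string of dimension $D=n+3$ and horizon radius $1$ is
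$$g_0=-f\,dv^2+2\,dv\,dr+r^2\gamma+dz^2,\qquad f=1-r^{1-n},\qquad z\in S^1_L=\mathbb R/L\mathbb Z .$$

Gregory and Laflamme [GL] found numerically that the linearized Einstein equations have growing modes proportional to $e^{ikz}$ for $0<|k|<k_{GL}$. The threshold corresponds to the negative mode of the Riemannian Schwarzschild metric [GPY]. Following Kol and Sorkin [KS, Ko], we define $-k_{GL}^2$ as the bottom of the spectrum of
$$\mathcal Ku=-r^{-n}(r^nfu')'-\frac{2(n^2-1)f'^2}{(2nf+rf')^2}\,u \tag{1}$$
on $L^2((1,\infty),r^ndr)$, with form core $C_c^\infty([1,\infty))$. Numerically, $k_{GL}\approx0.876,\ 1.269,\ 1.581$ for $D=5,6,7$ [HM].

The rigorous results on the dynamics are linear.

- Hollands–Wald [HW] and Prabhu–Wald [PW] obtained exponentially growing linear perturbations at sufficiently long wavelength, with no explicit range.
- Collingbourne [Co] constructed growing modes for $D=5$ and $0.3\le|k|\le0.8$. He lists the nonlinear problem as a direction for further work.

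The related Riemannian instability is now known in all dimensions by work of Ozuch and Delay; see [De]. The nonlinear evolution has been studied numerically [LP] and by formal large-$D$ expansions [EST]. To our knowledge, nonlinear instability has not been proved for any $D$ or $L$.

### 1.2 Results

Put $t=v-r$, and regard $r$ as $|x|$ for $x\in\mathbb R^{n+1}$. Then
$$g_0=-dt^2+|dx|^2+dz^2+r^{1-n}(dt+dr)^2. \tag{2}$$
Let $\Sigma=\{|x|\ge\frac12\}\times S^1_L$ and $\Sigma_t=\{t\}\times\Sigma$. These spacelike slices cross the horizon and end on a trapped surface.

The growth rate $\Lambda>0$ is defined in (8). Using Cartesian components, $\partial=(\partial_t,\partial_x,\partial_z)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$, set
$$\|u(t)\|_s=\sum_{|I|\le s}\big\|e^{\Lambda\langle x\rangle/2}\,\partial^Iu(t)\big\|_{L^2(\Sigma)} .$$

A meaningful instability must survive changes of coordinates and of the parameters of the string. For a metric $g$ and a point $p$, list the moduli of the complex eigenvalues of the curvature operator on 2-vectors at $p$ in increasing order, with algebraic multiplicity. Define
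$$\nu_g(p)=\text{the }(n+2)\text{-th number in this list}.$$
This is a continuous, diffeomorphism-invariant function of the 2-jet of $g$.

If $g$ has a nonzero parallel vector field $e$, the curvature operator annihilates the $(n+2)$-dimensional space $e\wedge T_p$, so $\nu_g\equiv0$. Thus $\nu$ vanishes on every uniform string, whatever its mass, length, boost or rotation.

**Theorem 1.** *Let $n\ge2$ and $L>2\pi/k_{GL}$. There are $T\in\mathbb R$ and a smooth $O(n+1)$-invariant Lorentzian metric $g$ on $(-\infty,T]\times\Sigma$ with $\operatorname{Ric}(g)=0$ and the following properties.*

*(a) For every $s$ there is $C_s$ such that $\|(g-g_0)(t)\|_s\le C_se^{\Lambda t}$ for $t\le T$.*

*(b) Each $\Sigma_{t_0}$ is spacelike with trapped boundary, and its future domain of dependence contains $[t_0,T]\times\Sigma$.*

*(c) For any $1<r_1<r_2$ there are $c_0>0$ and $T'\le T$ such that*
$$\max_{\Sigma_t\cap\{r_1\le r\le r_2\}}\nu_g\ \ge\ c_0e^{\Lambda t}\qquad\text{for all }t\le T'.$$

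**Corollary 2 (nonlinear orbital instability).** *Let $L>2\pi/k_{GL}$. There is $\theta>0$ such that, for every $s$ and every small $\varepsilon>0$, there are smooth vacuum initial data on $\Sigma$ with the following properties.*

- *Their metric and second fundamental form differ from those of the string by at most $\varepsilon$ in $e^{-\Lambda\langle x\rangle/2}H^s$. In particular, they have the same ADM mass and asymptotic circle length.*
- *Their Cauchy development contains a point $p$ with $2\le r(p)\le3$ and $\nu(p)\ge\theta$. It is reached after time $\Lambda^{-1}\log(1/\varepsilon)+O_s(1)$.*

Since $\theta$ is independent of $s$ and $\varepsilon$, no choice of gauge keeps these solutions $C^2$-close to the family of nearby uniform strings. Section 5 extends the result to black branes.

Call a tensor *invariant* if it is $O(n+1)$-invariant. An invariant symmetric 2-tensor $E$ consists of components in $(v,r,z)$ and a spherical part $E_S\gamma$. A *growing mode* is an invariant solution $e^{\sigma t+ikz}\tilde h(r)$ of the linearized equations with $\operatorname{Re}\sigma>0$ that is not pure gauge. We require $\tilde h$ to be smooth on $[1,\infty)$ and to decay exponentially with all derivatives.

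**Theorem 3 (sharp linear threshold).** *For every $n\ge2$, a growing mode with wavenumber $k\in\mathbb R$ exists if and only if $0<|k|<k_{GL}$. All growth rates $\sigma$ are real, and the largest is the number $\lambda(k)$ defined in (4). Moreover, $k_{GL}^2\ge(n-1)/2$.*

Theorem 1 therefore covers every length at which such a mode exists. We make no claim about the end state, about null infinity, or about nonlinear stability of shorter strings.

### 1.3 Method

We adapt the scheme used by Jang, Tice and Wang [JTW] for the Rayleigh–Taylor instability, which builds on [GT, GS]. One constructs the fastest growing mode variationally. The same variational principle controls the *inhomogeneous* linear problem at every rate above the maximal rate $\Lambda$. Nonlinear terms have rate at least $2\Lambda$, so they can be treated as corrections. Here the Einstein constraints play the role of their compatibility conditions.

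In place of their bootstrap estimate, we iterate the correction to all orders, as in Grenier [Gr]. We then solve from $t=-\infty$, in the spirit of [DM, DHR].

The main new steps are a comparison identity that locates the threshold (Section 2), and a solvability theorem for the linearized Einstein equations with sources that is valid smoothly across the horizon (Section 3). The homogeneous form of our master equation is that of Hovdebo and Myers [HM].

## 2. The variational growth rate

We often use $r^nf'=n-1$, $f''=-nf'/r$ and $rf'=(n-1)(1-f)$. For $k\in\mathbb R$ and $r>0$, define
$$H=2k^2r+nf'>0,\qquad w=\frac1{r^nH^2},\qquad q=1-\frac{2(n+1)f'}{H}.$$
Then
$$H'=2k^2-\frac{n^2f'}r=2(n+1)k^2-\frac nrH. \tag{3}$$
Define $\lambda(k)\ge0$ by
$$-\lambda(k)^2=\inf_{0\ne\varphi\in C_c^\infty(1,\infty)}\frac{E_k(\varphi)}{\int_1^\infty wf^{-1}\varphi^2\,dr},\qquad E_k(\varphi)=\int_1^\infty w\,(f\varphi'^2+k^2q\varphi^2)\,dr. \tag{4}$$

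To see that this makes sense, let $y\in\mathbb R$ be the tortoise coordinate on $r>1$, so that $dy=dr/f$. With $\Psi=w^{1/2}\varphi$, the quotient in (4) is the Rayleigh quotient of
$$\mathcal A_k=-\partial_y^2+V_k,\qquad V_k=fk^2q+w^{-1/2}\partial_y^2(w^{1/2})$$
on $L^2(\mathbb R)$. The potential is smooth, tends to $0$ at $-\infty$, and tends to $k^2$ at $+\infty$. The essential spectrum is therefore $[0,\infty)$. So $\lambda(k)$ is well defined, and $-\lambda(k)^2$ is an eigenvalue whenever $\lambda(k)>0$.

**Proposition 4.** *We have $k_{GL}^2\ge(n-1)/2$, and $\lambda(k)>0$ if and only if $0<|k|<k_{GL}$.*

The form $E_k$ is not visibly monotone in $k$. We instead transform the ground state of $\mathcal K$ into a positive subsolution or supersolution for each $k$.

*Proof.* **Step 1: the ground state of $\mathcal K$.** Set
$$N=f+\frac{rf'}{2n}=\frac{n-1+(n+1)f}{2n},\qquad \ell=\frac{N'}N=\frac{(n+1)f'}{2nN},\qquad \omega=\frac{r^n}{N^2}.$$
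The potential in (1) equals $-2\ell(f'-f\ell)$. Since $r^nN'$ is constant,
$$N\,\mathcal K(\psi/N)=-\omega^{-1}(\omega f\psi')'-f'\ell\,\psi .$$
For $\psi=1-f>0$, the right side is $f'(f'-(1+f)\ell)=-f'^2/(nN)<0$. Cutting this function off at $r\sim R$ changes the quadratic form by $O(R^{1-n})$. Hence the bottom of the spectrum of $\mathcal K$ is negative.

The operator $\mathcal K$ is the radial part of a Schrödinger operator on the Riemannian Schwarzschild manifold, with a smooth potential tending to zero. It therefore has a positive $L^2$ ground state $\psi/N$, smooth on $[1,\infty)$. This satisfies
$$(\omega f\psi')'=\omega\,(k_{GL}^2-f'\ell)\,\psi. \tag{5}$$

We claim that $\psi'\le0$. The function $k_{GL}^2-f'\ell$ is increasing, and $\omega f\psi'$ vanishes at $r=1$. If $\omega f\psi'$ were positive somewhere, it would be increasing from that point on. This contradicts $\psi/N\in L^2$.

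Consequently $\alpha=(f'-2f\psi'/\psi)^{-1}$ is smooth and positive on $[1,\infty)$. Equation (5) becomes
$$\alpha'+\frac{(f'\alpha-1)^2}{2f}+\Big(2\ell-\frac nr\Big)\alpha=2k_{GL}^2\alpha^2. \tag{6}$$

**Step 2: a comparison function.** Let $k\ne0$, and define
$$J=\frac{(n+1)f}{N},\qquad Z=H\alpha+J>0,\qquad \rho=\frac12\Big(f'-\frac HZ\Big).$$
Since $\rho(1)=0$, the function $\varphi=\exp\int_1^r\rho/f$ is smooth and positive on $[1,\infty)$. Since $\rho<f'/2$, the quotient $\varphi/\sqrt f$ is decreasing. Thus $w\varphi^2$ is bounded. Moreover,
$$(wf\varphi')'-k^2qw\varphi=w\mathcal D\varphi,\qquad \mathcal D=\rho'+\frac{\rho^2}f+\frac{w'}w\rho-k^2q .$$
We claim that
$$\mathcal D=(k_{GL}^2-k^2)\Big(\frac{H\alpha}Z\Big)^2. \tag{7}$$

Substitute $\rho$ and $w'/w=-n/r-2H'/H$, and then use (3):
$$\begin{aligned}
2Z^2\mathcal D&=HZ'+\frac{(f'Z-H)^2}{2f}+\Big(H'+\frac nrH\Big)Z-\Big(\frac{2nf'}r+\frac{2f'H'}H+2k^2q\Big)Z^2\\
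&=HZ'+\frac{(f'Z-H)^2}{2f}+2k^2Z(n+1-Z).
\end{aligned}$$
We have $f'J/f=2n\ell$, $J'=2n\ell-\ell J$ and $n+1-J=r\ell$. The three terms on the last line are therefore
$$\begin{gathered}
H^2\alpha'+HH'\alpha+H(2n\ell-\ell J),\\
H^2\frac{(f'\alpha-1)^2}{2f}+2n\ell H(f'\alpha-1)+n\ell f'J,\\
-2k^2H^2\alpha^2+2k^2H\alpha\,(2r\ell-n-1)+2k^2r\ell J.
\end{gathered}$$
Leave the fraction unexpanded. The other terms free of $\alpha$ cancel. By (3), the other terms linear in $\alpha$ sum to $H^2(2\ell-n/r)\alpha$. Now (6) gives (7).

**Step 3: conclusion.** For $\zeta\in C_c^\infty(1,\infty)$, integration by parts gives
$$E_k(\varphi\zeta)=\int_1^\infty w\varphi^2\,(f\zeta'^2-\mathcal D\zeta^2)\,dr .$$
If $|k|\ge k_{GL}$, this is nonnegative by (7). Clearly $E_0\ge0$ as well.

If $0<|k|<k_{GL}$, take $\zeta=\zeta_0(y/R)$, where $\zeta_0\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. The first term is $\int w\varphi^2(\partial_y\zeta)^2dy=O(1/R)$. The second is at most a fixed negative number. So $E_k(\varphi\zeta)<0$ for large $R$.

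Finally, for $k\neq0$ the substitution $r\mapsto r^nH$ gives
$$\lim_{R\to\infty}E_k(\zeta)=\int_1^\infty k^2qw\,dr=\frac{2k^2-(n-1)}{2(n+1)H(1)^2}.$$
This is negative for $k^2<(n-1)/2$, which proves the lower bound. ∎

When $L>2\pi/k_{GL}$, we can therefore define
$$\Lambda=\max_{k\in(2\pi/L)\mathbb Z}\lambda(k)=\lambda(k_*)>0. \tag{8}$$
The maximum is attained because only finitely many of these values are nonzero.

## 3. The linearized equations with sources

Fix $a>0$. Let $\mathcal S$ be the space of smooth functions on $(0,\infty)$ that, together with all their derivatives, are $O(e^{-\delta r})$ as $r\to\infty$ for every $\delta<a$. No condition is imposed at $r=0$.

For $\sigma\ge a$, put $\mathcal S_\sigma=e^{-\sigma r}\mathcal S$. This space is preserved by differentiation, by integration from infinity, and by multiplication by rational functions without poles in $(0,\infty)$.

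An invariant tensor has *type $(\sigma,k)$* if its components lie in $e^{\sigma v+ikz}\mathcal S_\sigma=e^{\sigma t+ikz}\mathcal S$. Write $\delta\mathrm{Ric}$ for the linearization of $\operatorname{Ric}$ at $g_0$. Every tensor $S=\delta\mathrm{Ric}(h)$ satisfies the Bianchi identity
$$\operatorname{div}_{g_0}\big(S-\tfrac12(\operatorname{tr}S)g_0\big)=0. \tag{9}$$

**Proposition 5.** *Let $\sigma\ge a$ and $k\in\mathbb R$.*

*(i) If $\sigma>\lambda(k)$, then every $S$ of type $(\sigma,k)$ satisfying (9) equals $\delta\mathrm{Ric}(h)$ for some $h$ of type $(\sigma,k)$.*

*(ii) If $\sigma=\lambda(k)$, then $\delta\mathrm{Ric}(h)=0$ has a solution of type $(\sigma,k)$ and of the form (11) below. For this solution, $X=ikU-\sigma c-fc'$ is real, analytic and not identically zero on $(1,\infty)$.*

### 3.1 The scalar equation

Define
$$P_{k,\sigma}\Phi=w^{-1}\big(w(f\Phi'+\sigma\Phi)\big)'+\sigma\Phi'-k^2q\Phi .$$
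On $r>1$, the substitution $\Psi=w^{1/2}e^{\sigma y}\Phi$ turns $P_{k,\sigma}\Phi=F$ into
$$(\mathcal A_k+\sigma^2)\Psi=-fw^{1/2}e^{\sigma y}F. \tag{10}$$

**Lemma 6.** *Let $\sigma\ge a$. If $\sigma>\lambda(k)$, then $P_{k,\sigma}:\mathcal S_\sigma\to\mathcal S_\sigma$ is onto. If $\sigma=\lambda(k)$, its kernel contains a real function that is not identically zero on $(1,\infty)$.*

*Proof.* For $F\in\mathcal S_\sigma$, the right side of (10) is in $L^2(\mathbb R)$. In the first case, let $\Psi\in H^2(\mathbb R)$ solve (10). In the second, take $F=0$ and let $\Psi$ be a real ground state. We show that $\Phi=w^{-1/2}e^{-\sigma y}\Psi$ extends to a solution in $\mathcal S_\sigma$.

*At infinity.* Let $0<\delta<a$. Since $y=r+O(\log r)$, the right side of (10) is $O(e^{-\delta y})$. Also $\Psi\to0$, and $V_k+\sigma^2-\delta^2$ has a positive limit. Comparison with a multiple of $e^{-\delta y}$ gives $\Psi=O(e^{-\delta y})$. The equation and interpolation give the same bound for all derivatives.

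*At the horizon.* The only singular point of $P_{k,\sigma}$ in $(0,\infty)$ is $r=1$. It is regular singular, with exponents $0$ and $-\mu$, where $\mu=2\sigma/(n-1)>0$. Hence there is an analytic homogeneous solution $\Phi_0$ with $\Phi_0(1)=1$.

Seek a particular solution near $r=1$ of the form $\Phi_1=\Phi_0\int_1^r\eta$. After $\eta$ is multiplied by a smooth nonvanishing integrating factor, its equation takes the form
$$(r-1)\tilde\eta'+(1+\mu)\tilde\eta=\tilde F,$$
with $\tilde F$ smooth. The function $\tilde\eta(r)=\int_0^1\tau^\mu\tilde F(1+\tau(r-1))\,d\tau$ is a solution that is smooth across $r=1$.

Under our substitution, $\Phi_0$ and $\Phi_1$ become $O(e^{\sigma y})$ as $y\to-\infty$. A homogeneous solution independent of $\Phi_0$ becomes comparable to $e^{-\sigma y}$, which is not in $L^2$. So $\Phi-\Phi_1$ is a multiple of $\Phi_0$. Thus $\Phi$ extends smoothly across $r=1$, and then to $(0,1)$ by the regular ODE. ∎

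### 3.2 The equations in an ingoing gauge

We seek
$$h=e^{\sigma v+ikz}\big[-(rM+2f\beta)\,dv^2+2\beta\,dv\,dr+2U\,dv\,dz+2c\,dz^2\big], \tag{11}$$
where $M,\beta,U,c$ are functions of $r$. Let $\mathcal E=\delta\mathrm{Ric}(h)$, and omit the exponential factor. Then
$$\begin{aligned}
\mathcal E_{rr}&=\tfrac nr\beta'-c'', &&\text{(12a)}\\
2\mathcal E_{rz}&=r^{-n}(r^nU')'+ik\big(\tfrac nr\beta-\beta'\big), &&\text{(12b)}\\
\mathcal E_{zz}&=r^{-n}\big(r^n(ikU-fc')\big)'-2\sigma c'-\tfrac{n\sigma}rc+k^2\beta, &&\text{(12c)}\\
r^{-1}\mathcal E_S&=ikU-\sigma c-fc'-f\beta'-rM'-nM, &&\text{(12d)}\\
2\mathcal E^r{}_z&=-\sigma U'-ik\big[(\sigma+f')\beta+2f\beta'+rM'+(n+1)M\big], &&\text{(12e)}\\
2\mathcal E^r{}_v&=-(n\sigma+k^2r)M-k^2f\beta+(2\sigma-f')(ikU-\sigma c)+f(ikU'-2\sigma c'). &&\text{(12f)}
\end{aligned}$$

To verify these formulas, absorb the exponential into the unknowns and write $h=\hat h+2A\,dz+2c\,dz^2$, with $A=U\,dv$. With indices and operators on the Schwarzschild factor, the variation formula for the Ricci tensor reads
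$$\begin{aligned}
\mathcal E_{\mu\nu}&=\delta\hat R_{\mu\nu}(\hat h)-\nabla_\mu\nabla_\nu c+\partial_z\nabla_{(\mu}A_{\nu)}-\tfrac12\partial_z^2\hat h_{\mu\nu},\\
2\mathcal E_{\mu z}&=\nabla^\nu(\nabla_\mu A_\nu-\nabla_\nu A_\mu)+\partial_z(\nabla^\nu\hat h_{\mu\nu}-\nabla_\mu\operatorname{tr}\hat h),\\
\mathcal E_{zz}&=\partial_z\nabla^\mu A_\mu-\Box c-\tfrac12\partial_z^2\operatorname{tr}\hat h .
\end{aligned}$$
The tensor $\hat h$ is the variation of $-e^{2\beta}G\,dv^2+2e^\beta dv\,dr+r^2\gamma$, where $G=f+rM$. This metric has
$$\hat R_{rr}=\tfrac nr\beta',\qquad \hat R^r{}_v=-\tfrac n{2r}\partial_vG,\qquad \hat R_S=n-1-r^{2-n}e^{-\beta}(e^\beta r^{n-1}G)'.$$
The remaining terms are computed from
$$\begin{gathered}
\hat h^v{}_v=\hat h^r{}_r=\beta,\qquad \hat h^v{}_r=0,\qquad \hat h^r{}_v=-rM-f\beta,\\
A^\mu\partial_\mu=U\partial_r,\qquad \Gamma^r_{vv}=\tfrac12ff',\qquad \Gamma^r_{vr}=-\tfrac12f'.
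\end{gathered}$$
One also uses that an invariant symmetric tensor with $E_{rr}=E_S=0$ satisfies $\nabla_\alpha E^\alpha{}_\mu=r^{-n}\partial_\alpha(r^nE^\alpha{}_\mu)$ for $\mu\in\{v,r,z\}$.

As in the Bondi formalism, we call the $rr$, $rz$, $zz$ and spherical components of $\mathcal E=S$ the *main equations*. We call the components (12e) and (12f) the *constraints*.

**Lemma 7.** *Suppose that $S$ satisfies (9) and the main equations hold on an interval. If the constraints hold at one point, then $\mathcal E=S$ on the interval. The same conclusion holds on $(0,\infty)$ if, instead, $h$ and $S$ have type $(\sigma,k)$.*

*Proof.* The tensor $E=\mathcal E-S$ satisfies (9) and has trace $2E_{vr}$. The $r$ component of (9) gives $nE_{vr}/r=0$. The other components then give
$$(r^nE_{vz})'=0,\qquad (r^nE_{vv})'+ikr^nE_{vz}=0 .$$
Here $E_{vz}=E^r{}_z$ and $E_{vv}=E^r{}_v$. These functions vanish identically if they vanish at one point or decay exponentially. ∎

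### 3.3 Proof of Proposition 5

If $k=0$, only (i) is relevant. Equation (12c) reads $P_{0,\sigma}c=-S_{zz}$, which Lemma 6 solves. We then obtain $\beta,U,M$ from (12a), (12b) and (12d) by integration from infinity, and apply Lemma 7.

Now let $k\ne0$. We write $\equiv$ for equality up to a specific source term that does not depend on the unknowns. Each source term is obtained from $S$ by a linear differential operator whose coefficients are rational and have no poles in $(0,\infty)$. It therefore lies in $\mathcal S_\sigma$, and vanishes when $S=0$. The reduction below never divides by $f$.

**Step 1: a first-order system.** Put
$$X=ikU-\sigma c-fc',\qquad B=k^2\beta-\sigma c',\qquad C=c''.$$
The main equations are equivalent to
$$\begin{aligned}
B'&\equiv(k^2r/n-\sigma)\,C, &&\text{(13a)}\\
(fC)'+\tfrac nrfC+(2\sigma+f')C&\equiv\tfrac nrB-\tfrac n{r^2}X, &&\text{(13b)}\\
X'+\tfrac nrX&\equiv-B, &&\text{(13c)}\\
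rM'+nM&\equiv X-\tfrac rnfC. &&\text{(13d)}
\end{aligned}$$
Equations (13a), (13c) and (13d) follow directly, using $\beta'\equiv rC/n$. For (13b), multiply (12b) by $ik$ and use
$$ikU'=X'+(\sigma+f')c'+fC,\qquad X''+\tfrac nrX'\equiv-B'+\tfrac n{r^2}X .$$

Given (13), the same substitutions turn the constraints into
$$\begin{aligned}
(2\sigma+f')B+(k^2r/n-\sigma)fC+(k^2+n\sigma/r)X+k^2M&\equiv0, &&\text{(14a)}\\
-2fB+f^2C+(2\sigma-f'-nf/r)X-(n\sigma+k^2r)M&\equiv0. &&\text{(14b)}
\end{aligned}$$
The determinant of (14) in the variables $(B,C)$ is $f^2H/n$.

**Step 2: the master equation.** Define $\phi=2X-nM$ and $Y=f'X+k^2rM$, so that
$$X=\frac{nY+k^2r\phi}H,\qquad M=\frac{2Y-f'\phi}H. \tag{15}$$
Eliminate $B$ and $fC$ from (14) using (13c) and (13d). Equations (14b) and (14a) become, respectively,
$$f\big(\phi'+\tfrac nr\phi\big)+\sigma\phi\equiv Y, \tag{16}$$
$$Y'+\sigma\big(\phi'+\tfrac nr\phi\big)\equiv k^2\phi+2k^2M-\frac{2nf'}rX=k^2q\phi+\frac{2H'}HY .$$
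The last equality uses (15) and (3). Hence $\Phi=r^n\phi$ satisfies
$$P_{k,\sigma}\Phi=F, \tag{17}$$
where $F\in\mathcal S_\sigma$ is determined by $S$ and vanishes when $S=0$.

**Step 3: the converse away from the horizon.** Let $I$ be $(0,1)$ or $(1,\infty)$, and fix $r_0\in I$. Prescribe $(X,M)(r_0)$ arbitrarily, and determine $(B,C)(r_0)$ from (14). Then solve the system (13), which is regular on $I$.

This solution comes from a tensor (11), obtained by choosing
$$c''=C,\qquad \beta=\frac{B+\sigma c'}{k^2},\qquad U=\frac{X+\sigma c+fc'}{ik}. \tag{18}$$
By Lemma 7, (14) holds throughout $I$, so $r^n\phi$ solves (17). By (15) and (16), its Cauchy data at $r_0$ are a bijective affine function of $(X,M)(r_0)$. Therefore every solution of (17) on $I$ comes from a solution of (13) and (14).

**Step 4: crossing the horizon.** Let $\Phi\in\mathcal S_\sigma$ be the solution of (17) given by Lemma 6. Step 3 gives $(X,M,B,C)$ on both intervals. On each, they are recovered from $\Phi$ by the same sequence of formulas:

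1. $Y$ from (16), and then $X,M$ from (15);
2. $B$ from (13c), and the product $fC$ from (13d);
3. $C$ from (13b), by inserting the expression for $fC$ and dividing by $2\sigma+f'>0$.

Each formula defines an element of $\mathcal S_\sigma$. So all four functions extend smoothly across $r=1$, and (13) holds there by continuity. Define $c,\beta,U\in\mathcal S_\sigma$ by (18), integrating from infinity. Lemma 7 gives $\delta\mathrm{Ric}(h)=S$.

In case (ii), $\Phi$ is real and analytic on $(1,\infty)$, and hence so is $X$. If $X$ vanished identically there, then (13c), (13a) and (14a) would give $B=C=M=0$ in turn. This would force $\Phi=0$, a contradiction. ∎

### 3.4 Proof of Theorem 3

For $0<|k|<k_{GL}$, apply Proposition 5(ii) with $a=\sigma=\lambda(k)$. For any tensor (11),
$$\delta\Gamma^r_{zz}=Xe^{\sigma v+ikz}. \tag{19}$$
Suppose $h=\mathcal L_\xi g_0$. By averaging, we may take $\xi$ invariant. Then $h_S=0$ forces $\xi^r=0$, so $\delta\Gamma^r_{zz}=\partial_z^2\xi^r=0$. Since $X$ is not identically zero, $h$ is not pure gauge.

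Conversely, consider any growing mode. For an invariant vector field $\xi$ proportional to $e^{\sigma v+ikz}$, the spherical, $rr$ and $rz$ components of $\mathcal L_\xi g_0$ are
$$2r\xi^r,\qquad 2\partial_r\xi^v,\qquad \partial_r\xi^z+ik\xi^v.$$
Solving for $\xi$ successively, with integration from infinity, puts the mode in the form (11).

The derivation of (17) remains valid for complex $\sigma$. It gives $P_{k,\sigma}\Phi=0$, where we take $\Phi=c$ if $k=0$. The associated $\Psi$ is in $L^2(\mathbb R)$ and satisfies $\mathcal A_k\Psi=-\sigma^2\Psi$.

If $\Psi=0$, the reconstruction formulas and decay give $h=0$, so the original mode was pure gauge. Hence $\Psi\ne0$. Self-adjointness shows that $\sigma$ is real and $0<\sigma\le\lambda(k)$. Proposition 4 completes the proof. ∎

## 4. Construction of the vacuum spacetime

From now on $L>2\pi/k_{GL}$, the numbers $\Lambda,k_*$ are as in (8), and $a=\Lambda$.

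### 4.1 A formal solution

Let $\mathcal T_j$ be the space of real tensors that are sums of tensors of type $(j\Lambda,mk_*)$, with $m\in\mathbb Z$ and $|m|\le j$. Let $h_1\in\mathcal T_1$ be the real part of the solution in Proposition 5(ii) for $(\sigma,k)=(\Lambda,k_*)$.

We construct $h_j\in\mathcal T_j$ such that
$$\operatorname{Ric}\Big(g_0+\sum_{j\ge1}\epsilon^jh_j\Big)=0$$
as a formal power series in $\epsilon$. Suppose that $h_1,\dots,h_{j-1}$ have been found, where $j\geq 2$. Then
$$\operatorname{Ric}\Big(g_0+\sum_{i<j}\epsilon^ih_i\Big)=\epsilon^jQ_j+O(\epsilon^{j+1}).$$

The components of $Q_j$ are sums of products of derivatives of components of the $h_i$, with indices $i$ adding up to $j$. The coefficients are rational in $r$ and have no poles in $(0,\infty)$. Thus $Q_j\in\mathcal T_j$.

The $\epsilon^j$ coefficient of the contracted Bianchi identity says that $Q_j$ satisfies (9). So does each of its Fourier components in $z$. By the maximality of $\Lambda$,
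$$j\Lambda>\Lambda\ge\lambda(mk_*)\qquad\text{for all }m\in\mathbb Z .$$
Apply Proposition 5(i) to each Fourier component and take the real part of the sum. This gives $h_j\in\mathcal T_j$ with $\delta\mathrm{Ric}(h_j)=-Q_j$, which completes the induction.

### 4.2 An approximate solution

We extend the problem to $\tilde\Sigma=\mathbb R^{n+1}\times S^1_L$, and use the same norms there. Let $0\le\chi_0\le1$ be smooth, equal to $0$ for $r\le\frac18$ and to $1$ for $r\ge\frac14$. Define $\tilde g_0$ by replacing $r^{1-n}$ in (2) with $\chi_0r^{1-n}$. This is a smooth Lorentzian metric with $\tilde g_0^{-1}(dt,dt)\le-1$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Since $\|\chi_0h_j(t)\|_s\le C_{j,s}e^{j\Lambda t}$, we can choose negative times $t_j\to-\infty$ such that
$$\|\chi(t-t_j)\chi_0h_j(t)\|_j\le2^{-j}e^{(j-1)\Lambda t}.$$
Set
$$g_{\rm ap}=\tilde g_0+\chi_0\sum_{j\ge1}\chi(t-t_j)h_j .$$
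For every $m\ge0$ and every $s$,
$$\Big\|g_{\rm ap}-\tilde g_0-\chi_0\sum_{j\le m}h_j\Big\|_s=O(e^{(m+1)\Lambda t})\qquad(t\to-\infty). \tag{20}$$

In particular, there is $T_0$ such that, for $t\le T_0$, the metric $g_{\rm ap}$ is uniformly Lorentzian with uniformly spacelike $t$-slices. By Section 4.1 and Taylor's formula, $\operatorname{Ric}(g_0+\sum_{j\le m}h_j)$ is $O(e^{(m+1)\Lambda t})$ in each weighted norm over $r\ge\frac14$. Together with (20), this gives
$$\|\chi_0(r/2)\operatorname{Ric}(g_{\rm ap})(t)\|_s\le C_{s,\kappa}e^{\kappa t}\qquad\text{for all }s,\ \kappa>0,\ t\le T_0. \tag{21}$$

### 4.3 Removing the error

We use the wave gauge relative to $g_{\rm ap}$. Define
$$\Upsilon^\mu(g)=g^{\alpha\beta}\big(\Gamma(g)-\Gamma(g_{\rm ap})\big)^\mu_{\alpha\beta},\qquad \mathcal G(g)=\operatorname{Ric}(g)-\tfrac12\mathcal L_{\Upsilon(g)}g .$$
The principal part of $\mathcal G$ is $-\frac12g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}$, and $\mathcal G(g_{\rm ap})=\operatorname{Ric}(g_{\rm ap})$. We solve
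$$\mathcal G(g)-\mathcal G(g_{\rm ap})=-\chi_0(r/2)\operatorname{Ric}(g_{\rm ap}),\qquad g=g_{\rm ap}+e^{-\Lambda\langle x\rangle/2}u. \tag{22}$$

After multiplication by $e^{\Lambda\langle x\rangle/2}$, this is a quasilinear wave system for $u$. Its coefficients are bounded with all derivatives for small $(u,\partial u)$. Indeed, the left side vanishes at $u=0$, and all positive-order derivatives of $\langle x\rangle$ are bounded.

Write $g^{-1}/g^{tt}=(\partial_t-b^i\partial_i)^2-a^{ij}\partial_i\partial_j$, where $a^{ij}$ is uniformly positive definite. In the variables $\mathbf u=(u,(\partial_t-b^i\partial_i)u,\partial_iu)$, equation (22) becomes a symmetric hyperbolic system
$$\mathsf A^0(t,x,z,\mathbf u)\,\partial_t\mathbf u+\mathsf A^i(t,x,z,\mathbf u)\,\partial_i\mathbf u=\mathsf N(t,x,z,\mathbf u)+\mathsf F(t,x,z),$$
with $\mathsf N(\cdot,0)=0$. By (21), $\mathsf F$ and all its derivatives are $O(e^{\kappa t})$ in $L^2$ for every $\kappa$.

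We use the standard local theory for such systems ([Ka]; [Ta, Ch. 16]) in the following form. Fix an integer $s_0>\frac{n+2}2+1$ and a small $\epsilon_0>0$. The solution with zero data at time $\tau$ exists, is unique, and remains in every $H^s$ as long as $t\le T_0$ and $\|\mathbf u\|_{H^{s_0}}\le\epsilon_0$. On that interval, the energy and Moser inequalities give
$$\|\mathbf u(t)\|_{H^s}\le K_s\int_\tau^te^{K_s(t-t')}\|\mathsf F(t')\|_{H^s}\,dt'\qquad(s\ge s_0).$$
The constant $K_s$ depends only on $s$, $\epsilon_0$ and the coefficient bounds. In particular, it is independent of $\tau$.

Taking $\kappa>K_s$, we obtain
$$\|\mathbf u(t)\|_{H^s}\le C_{s,\kappa}e^{\kappa t}, \tag{23}$$
uniformly in $\tau$. Choose $T\le T_0$ so that one such bound, with $s=s_0$, is at most $\epsilon_0/2$ for $t\le T$. By continuity, for each $\tau<T$ the solution exists on $[\tau,T]$. It satisfies (23) there for all $s$ and $\kappa$, and the equation gives the same bounds for time derivatives.

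These solutions are invariant, by uniqueness. By Arzelà–Ascoli, a subsequence converges in $C^\infty_{\rm loc}$ as $\tau\to-\infty$. The limit is a smooth invariant solution of (22) on $(-\infty,T]\times\tilde\Sigma$, with
$$\|(g-g_{\rm ap})(t)\|_s\le C_{s,\kappa}e^{\kappa t}\qquad\text{for all }s\text{ and }\kappa>0. \tag{24}$$
Restrict $g$ to $r\ge\frac12$, where (22) says that $\mathcal G(g)=0$. Estimates (20) and (24) give Theorem 1(a).

### 4.4 Causal structure and the Einstein equations

Near $r=\frac12$, we have $g_0^{-1}(dr,dr)=f<0$ and $g_0^{-1}(dr,dt)=r^{1-n}>0$. So $\nabla r$ is future timelike there, and $r$ decreases along future causal curves. The null expansions of $\partial\Sigma_t$ are $n\,dr(V)/r<0$, where $V$ is a future null normal.

After decreasing $T$, these strict inequalities also hold for $g$. Thus $\partial\Sigma_t$ is trapped, and $\{r=\frac12\}$ is a spacelike future boundary. A past-directed causal curve has bounded coordinate speed and cannot leave through this boundary. If inextendible, it therefore meets every earlier slice. This proves Theorem 1(b).

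It remains to show that $\Upsilon=0$. Applying the Bianchi identity to $\operatorname{Ric}(g)=\frac12\mathcal L_\Upsilon g$ gives
$$\nabla^\alpha\nabla_\alpha\Upsilon^\mu+\operatorname{Ric}(g)^\mu{}_\alpha\Upsilon^\alpha=0 .$$
The Cartesian components of $\Upsilon$, viewed as scalars, therefore satisfy $|\Box_g\Upsilon^\mu|\le K(|\Upsilon|+|\partial\Upsilon|)$, with $K$ uniform for $t\le T$.

Sum their Klein–Gordon energy-momentum tensors and contract with $-\nabla t$. The resulting energy $\mathfrak e(t)$ is comparable to $\int_{\Sigma_t}(|\Upsilon|^2+|\partial\Upsilon|^2)$. The outgoing flux through $r=\frac12$ is nonnegative, by the dominant energy condition. Gronwall's inequality gives
$$\mathfrak e(t)\le e^{K'(t-\tau)}\,\mathfrak e(\tau)\qquad(\tau<t\le T).$$
By (24), $\mathfrak e(\tau)=O(e^{\kappa\tau})$ for every $\kappa$. Letting $\tau\to-\infty$ gives $\Upsilon=0$, and hence $\operatorname{Ric}(g)=0$. In particular, the Einstein constraint equations hold exactly on every $\Sigma_t$.

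## 5. Growth of the curvature invariant

**Proof of Theorem 1(c).** By invariance, $g$ is a warped product $\bar g+R^2\gamma$ over the $(v,r,z)$ space. For $V$ tangent to the base and $e$ tangent to the sphere, the curvature operator acts by
$$V\wedge e\longmapsto-R^{-1}(\bar\nabla_V\bar\nabla R)\wedge e$$
[ON, Prop. 7.42]. Thus every eigenvalue of $-R^{-1}\bar\nabla^2R$ is an eigenvalue of the curvature operator.

For $g_0$, the curvature eigenvalues are
$$-\frac{f''}2,\qquad-\frac{f'}{2r},\qquad\frac{1-f}{r^2},\qquad0,$$
with multiplicities $1$, $2n$, $\binom n2$ and $n+2$. The first three are bounded away from zero on $[r_1,r_2]$. Hence, in this region, exactly $n+2$ curvature eigenvalues of $g$ tend to zero as $t\to-\infty$. For sufficiently negative $t$, the number $\nu_g$ is the largest of their moduli.

By (20) and (24), $g=g_0+h_1+O(e^{2\Lambda t})$ in $C^2$ on this region. Since $h_1$ has no spherical part, $R=r+O(e^{2\Lambda t})$ in $C^2$.

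For $g_0$, the endomorphism $\bar\nabla^2r$ is $\operatorname{diag}(f'/2,f'/2,0)$. Its zero eigenvalue is simple, so the first variation of that eigenvalue is the variation of the $zz$ entry. This variation is $-\delta\Gamma^r_{zz}$. By (19), the curvature operator of $g$ therefore has the eigenvalue
$$\frac{X(r)}r\,e^{\Lambda(t+r)}\cos(k_*z)+O(e^{2\Lambda t}).$$
By Proposition 5(ii), $X$ is analytic and not identically zero. It is therefore nonzero at some point of $[r_1,r_2]$. Evaluating there, at $z=0$, proves (c). This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Apply Theorem 1(c) with $[r_1,r_2]=[2,3]$. Fix any $t_*\le T'$, and set $\theta=c_0e^{\Lambda t_*}$. There is a point $p\in\Sigma_{t_*}$ with $2\le r(p)\le3$ and $\nu_g(p)\ge\theta$.

Take the data induced by $g$ on $\Sigma_{t_0}$, for $t_0<t_*$. Since $g_0$ is independent of $t$, Theorem 1(a) places them within $C_s'e^{\Lambda t_0}$ of the fixed data of the string. Choose $t_0$ so that this equals $\varepsilon$.

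By Theorem 1(b) and geometric uniqueness [CG], the region $\{t_0\le t\le T,\ r>\frac12\}$ embeds isometrically in the maximal development of these data. It contains $p$, and $t_*-t_0=\Lambda^{-1}\log(1/\varepsilon)+O_s(1)$. ∎

**The deviation is visible to distant observers.** After decreasing $T$, every curve in $r\ge2$ that is parametrized by $t$ and has Euclidean speed at most $1/10$ is timelike. Fix any event $o$ with $r(o)\ge2$, as far out as desired. For sufficiently negative $t_*$, the set $\Sigma_{t_*}\cap\{2\le r\le3\}$ lies in the past of $o$.

We may therefore choose $p$ in the past of $o$, with $\theta$ still independent of $s$ and $\varepsilon$. If $o$ can send a signal to infinity, so can $p$.

**Black branes.** Replace $S^1_L$ by a flat torus of dimension $d$. Suppose the torus admits a character $e^{i\xi\cdot\mathbf z}$ with $0<|\xi|<k_{GL}$. Apply Theorem 1 with $z=\xi\cdot\mathbf z/|\xi|$ and $L=2\pi/|\xi|$.

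The product of the resulting metric with the flat metric on $\xi^\perp$ is vacuum and descends to the torus. The extra directions only add zero curvature eigenvalues. Theorem 1 and Corollary 2 therefore hold for these branes, with $n+2$ replaced by $d(n+2)+\binom d2$ in the definition of $\nu$.

## References

- [CG] Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).
- [Co] S. C. Collingbourne, *The Gregory–Laflamme instability of the Schwarzschild black string exterior*, J. Math. Phys. 62 (2021); arXiv:2007.08441.
- [De] E. Delay, *Compactly supported instability of Riemannian Schwarzschild–Tangherlini metrics*, arXiv:2610.13507.
- [DHR] M. Dafermos, G. Holzegel, I. Rodnianski, *A scattering theory construction of dynamical vacuum black holes*, arXiv:1306.5364.
- [DM] T. Duyckaerts, F. Merle, *Dynamic of threshold solutions for energy-critical NLS*, Geom. Funct. Anal. 18 (2009).
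- [EST] R. Emparan, R. Suzuki, K. Tanabe, *Evolution and end point of the black string instability: large D solution*, Phys. Rev. Lett. 115 (2015), 091102.
- [GL] R. Gregory, R. Laflamme, *Black strings and p-branes are unstable*, Phys. Rev. Lett. 70 (1993), 2837.
- [GPY] D. Gross, M. Perry, L. Yaffe, *Instability of flat space at finite temperature*, Phys. Rev. D 25 (1982), 330.
- [Gr] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
- [GS] Y. Guo, W. Strauss, *Instability of periodic BGK equilibria*, Comm. Pure Appl. Math. 48 (1995).
- [GT] Y. Guo, I. Tice, *Linear Rayleigh–Taylor instability for viscous, compressible fluids*, SIAM J. Math. Anal. 42 (2010).
- [HM] J. Hovdebo, R. Myers, *Black rings, boosted strings and Gregory–Laflamme*, arXiv:hep-th/0601079.
- [HW] S. Hollands, R. Wald, *Stability of black holes and black branes*, Comm. Math. Phys. 321 (2013).
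- [JTW] J. Jang, I. Tice, Y. Wang, *The compressible viscous surface-internal wave problem: nonlinear Rayleigh–Taylor instability*, arXiv preprint (2015).
- [Ka] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).
- [Ko] B. Kol, *The power of action: "the" derivation of the black hole negative mode*, arXiv:hep-th/0608001.
- [KS] B. Kol, E. Sorkin, *LG (Landau–Ginzburg) in GL (Gregory–Laflamme)*, Class. Quantum Grav. 23 (2006), 4563.
- [LP] L. Lehner, F. Pretorius, *Black strings, low viscosity fluids, and violation of cosmic censorship*, Phys. Rev. Lett. 105 (2010), 101102.
- [ON] B. O'Neill, *Semi-Riemannian Geometry*, Academic Press, 1983.
- [PW] K. Prabhu, R. Wald, *Black hole instabilities and exponential growth*, arXiv:1501.02522.
- [Ta] M. Taylor, *Partial Differential Equations III: Nonlinear Equations*, Springer.
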